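\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{notn}[thm]{Notation}

\newcommand\R{\mathbb R}
\newcommand\B{\mathcal B}
\newcommand\F{\mathcal F}
\newcommand\I{\mathcal I}
\newcommand\E{\mathcal E}
\newcommand\cat{\mathsf}
\newcommand\one{\mathbf 1}
\newcommand\lot{\otimes^{\mathbb L}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\disp}{disp}

\begin{document}
\title{The unitary cohomology of the Brin--Thompson groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
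We compute the cohomology of the Brin--Thompson group $nV$, for $n\geq 2$, in every degree and with coefficients in every uniformly bounded representation on a superreflexive Banach space. The degrees in which it always vanishes are exactly those not divisible by $n$.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $C=\{0,1\}^{\mathbb N}$ be the Cantor set. The Brin--Thompson group $nV$ \cite{brin} consists of the homeomorphisms of $C^n$ that are given locally by replacing a finite prefix of each coordinate. It is infinite, simple \cite{brin2} and of type $F_\infty$ \cite{fmwz}. In this article we determine $H^k(nV,E)$ for all $n\geq 2$, all $k$ and all unitary representations $E$. The same answer holds for uniformly bounded representations on superreflexive Banach spaces.

The vanishing of $H^1$ for all unitary coefficients is Kazhdan's property (T). Following Bader and Sauer \cite{bs,bs2}, a group has property $[T_m]$ if its cohomology vanishes in degrees $1,\dots,m$ for all unitary representations, and property $(T_m)$ if it does so for those without invariant vectors. The known examples come essentially from lattices and buildings, where cohomology vanishes below the rank \cite{garland,dj,bs}. See \cite{bbbs} for $L^p$ coefficients, \cite{marchionna} for twin building lattices, and \cite{bggs} for the unitary cohomology of semisimple groups.

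For $nV$, Kato proved property FA \cite{kato}. The closest earlier result to ours is the recent theorem of Fournier-Facio, Sauer and Schesler that $nV$ has property (T) when $n$ is sufficiently large \cite{fss}. In higher degrees we know only of results for special coefficients: $nV$ is acyclic by a theorem of Li \cite{li}, and its $\ell^2$-homology vanishes by a theorem of Thumann \cite{thumann}. This leaves open which higher Kazhdan properties $nV$ has, and what its cohomology is where it does not vanish.

We answer both questions (Theorem \ref{thm:main}). For every uniformly bounded representation $E$ of $nV$ on a superreflexive space,
$$H^k(nV,E)=0\quad\text{unless $n$ divides $k$},$$
while
$$H^{jn}(nV,E)\cong\Big(E_U\Big/\sum_{l=1}^j\sum_{i=1}^n D^l_iE_U\Big)\otimes_{\mathfrak S_j}\sgn^{\otimes n}.$$
Here $U\subsetneq C^n$ is a union of $j$ disjoint boxes, and $E_U$ is the space of vectors fixed by the pointwise stabilizer of $U$. The operator $D^l_i$ compresses the $l^{\text{th}}$ box into each of its two halves in direction $i$, adds the results and subtracts the identity. For every $j\geq1$ the right side is nonzero for some unitary representation without invariant vectors (Proposition \ref{prop:nonzero}). Thus $nV$ has property $[T_{n-1}]$ but not $(T_n)$, like a $p$-adic group of rank $n$. Unlike the cohomology of such a group, its cohomology returns periodically above the rank. For instance, $2V$ has nonzero unitary cohomology in every even degree and in no odd degree.

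The computation rests on the interchange law, which also underlies the treatment of the Boardman--Vogt tensor product by Dwyer and Hess \cite{dh}. The $n$ ways of halving a cube are $n$ interchanging binary operations. Dwyer and Hess organize interchange by the \emph{matrix product} of symmetric sequences, which multiplies arities and is the arithmetic product of Maia and M\'endez \cite{mm}. They exploit the fact that the operations of one tensor factor then act by morphisms for the structure given by the others. We use the interchange law three times. It produces commuting contractions of affine spaces (Proposition \ref{prop:almost}). It produces mutually commuting left inverses for the operators $D^l_i$ (Proposition \ref{prop:inverse}). Finally it reduces the linear part of a resolution of $nV$ to a Koszul complex (Proposition \ref{prop:koszul}), in a variant of the resolution that Bremner and Dotsenko built from matrix products \cite{bd}.

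To pass from the linear part to the whole resolution, we regard the latter as a commutative algebra for Day convolution and apply Quillen's filtration by powers of the augmentation ideal \cite{quillen}. Symmetric monoidal groupoids were used in this spirit, for constant coefficients, by Szymik and Wahl \cite{sw} and by Li \cite{li}. The new point is that the filtration converges after completion to a suitable Banach algebra (Proposition \ref{prop:compare}).

The proofs of Propositions \ref{prop:koszul} and \ref{prop:compare} are homotopical rather than analytic, and we give them in the appendix.

\subsection*{Conventions}

Throughout, $n\geq2$, $\Omega=C^n$ and $G=nV$. We use that $G$ is perfect, and we fix a finite symmetric generating set $\Sigma$ of $G$ \cite{brin2}. The complement of $U\subseteq\Omega$ is denoted $U^c$.

Vector spaces are real. A complex representation is treated by restricting scalars. A uniformly bounded representation on a superreflexive space is isometric for some equivalent uniformly convex norm \cite[Proposition 2.3]{bfgm}. From now on, \emph{representation} means isometric representation on a uniformly convex Banach space.

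We use the mean ergodic theorem in the following form \cite{ab,brs}. If a group $N$ acts by linear isometries on a reflexive space $E$, then $E$ is the direct sum of $E^N$ and the closed span of the vectors $v-hv$, for $h\in N$. The projection onto $E^N$ is a strong limit of convex combinations of elements of $N$. If $N=\langle t\rangle$, it is the strong limit of the Ces\`aro means of the powers of $t$, and also of those of $t^{-1}$.

\section{Computing the cohomology}

\subsection{Frames and their matrix product}

For $a\in\{0,1\}$ and $1\leq i\leq n$, let $a_i:\Omega\to\Omega$ prefix the letter $a$ to the $i^{\text{th}}$ coordinate. These maps generate a monoid $W$. An element $w\in W$ is an $n$-tuple of words, whose total length we denote $|w|$. The interchange law is the identity
\begin{equation}\label{eqn:interchange}
a_i\,a'_j=a'_j\,a_i\qquad(i\neq j).
\end{equation}

A \emph{space} is a clopen subset of a finite disjoint union of copies of $\Omega$. An injection between spaces is \emph{admissible} if it is locally of the form $w'w^{-1}$, with $w,w'\in W$. Spaces and admissible bijections form a groupoid $\cat G$, symmetric monoidal under disjoint union, and $G=\cat G(\Omega,\Omega)$. A nonempty space is a finite disjoint union of boxes $w\Omega$, and $\Omega$ can be cut into any positive number of boxes. Hence all nonempty spaces are isomorphic.

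\begin{notn}
For a clopen set $U\subseteq\Omega$, let $G_U$ be the subgroup of $G$ that fixes $U^c$ pointwise. If $U\neq\emptyset$, then $G_U\cong G$. Every admissible bijection between proper clopen subsets of $U$ extends to an element of $G_U$. In particular, the groups $G_U$ with $\emptyset\neq U\neq\Omega$ are all conjugate.
\end{notn}

\begin{lem}\label{lem:frag}
If $U\cap U'\neq\emptyset$, then $G_{U\cup U'}=G_{U'}G_UG_{U'}G_UG_{U'}$.
\end{lem}

\begin{proof}
We may assume that neither set contains the other. Let $X=U\setminus U'$, $Y=U\cap U'$ and $g\in G_{U\cup U'}$. We modify $g$ four times by left multiplication. Since $gX\neq U\cup U'$, an element of $G_{U'}$ arranges that $gX$ does not contain $U$. An element of $G_U$ then moves $gX\cap U$ onto a proper subset of $Y$, so that $gX\subsetneq U'$. An element of $G_{U'}$ moves $gX$ into $Y$. Finally, an element of $G_U$ makes $g$ the identity on $X$, so that $g\in G_{U'}$.
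\end{proof}

\begin{defn}
A \emph{chart} of a space $U$ is an admissible injection $\Omega\to U$. The charts of $\Omega$ form a monoid $M$, with group of units $G$. A \emph{frame} of $U$ is a finite set of charts whose images partition $U$. The \emph{matrix product} of frames $x$ and $y$ of $\Omega$ is the frame
$$xy=\{\alpha\beta\mid\alpha\in x,\ \beta\in y\}.$$
\end{defn}

Let $\kappa_i=\{0_i,1_i\}$. By (\ref{eqn:interchange}) these frames commute, and we write $\kappa_I=\prod_{i\in I}\kappa_i$ for $I\subseteq\{1,\dots,n\}$.

To \emph{split} a frame in direction $i$ is to replace one of its charts $\alpha$ by $\alpha0_i$ and $\alpha1_i$. Write $x\leq y$ if $y$ is obtained from $x$ by a sequence of splittings. Let $1$ denote the frame $\{\mathrm{id}_\Omega\}$, and call $y$ \emph{dyadic} if $1\leq y$. If $x\leq y$, then $y=\bigcup_{\alpha\in x}\alpha y_\alpha$ for unique dyadic frames $y_\alpha$. This identifies the poset of frames above $x$ with a product of copies of the poset of dyadic frames.

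\begin{rmk}
Ordered frames of $\Omega$ form an operad $\mathcal P$. The ordered dyadic frames form the Boardman--Vogt tensor product of $n$ free operads on one binary generator \cite{bd}. The product $xy$ is the map $\mathcal P\square\mathcal P\to\mathcal P$ of \cite{dh}, after division by the symmetric groups. Dividing absorbs the transpose permutation in the interchange law, which is why the $\kappa_i$ commute.
\end{rmk}

\begin{notn}
For a frame $x$ of $\Omega$, let $\kappa_i^x=\{\lambda_0,\lambda_1\}$ be the frame of $\Omega$ determined by $\lambda_a\alpha=\alpha a_i$ for all $\alpha\in x$.
\end{notn}

\begin{lem}\label{lem:frames}
\begin{enumerate}
\item Any two frames of a space have a common upper bound.
\item We have $\kappa_i^x\kappa_j^x=\kappa_j^x\kappa_i^x$, and $\kappa_i^{gx}=g\kappa_i^xg^{-1}$ for $g\in G$.
\item If $y$ is obtained by splitting $x$ in a direction other than $i$, then $\kappa_i^y=\kappa_i^x$.
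\end{enumerate}
\end{lem}

\begin{proof}
For (1) it suffices to consider $\Omega$. Let $u_m=(\kappa_1\cdots\kappa_n)^m$. Then $x\leq xu_m$, and by compactness $xu_m\subset W$ for large $m$. A frame contained in $W$ can be split to give $u_{m'}$, for every large $m'$. Parts (2) and (3) follow from the definition and (\ref{eqn:interchange}).
\end{proof}

\subsection{Cohomology in degree 1}\label{sec:one}

We treat degree $1$ first. The role of interchange is easiest to see there, and the outcome supplies the Banach algebra needed in general.

Fix a function $\delta:(0,2]\to(0,1]$. Let $\E$ be the class of representations of $G$ on spaces in which
$$\|u\|,\|v\|\leq1\ \text{ and }\ \|u-v\|\geq\epsilon\quad\Longrightarrow\quad\|\tfrac12(u+v)\|\leq1-\delta(\epsilon).$$
Every representation belongs to such a class. The class $\E$ is closed under pullback along endomorphisms of $G$, and ultraproducts of its members are uniformly convex.

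\begin{notn}
For a representation $E$ and a clopen set $U\subseteq\Omega$, let $E_U$ be the space of $G_{U^c}$-invariant vectors, and let $p_U$ be the mean ergodic projection onto $E_U$. Then $\|p_U\|\leq1$ and $gp_Ug^{-1}=p_{gU}$. If $U'\subseteq U$, then $p_Up_{U'}=p_{U'}p_U=p_{U'}$. Note that $E_\emptyset=E^G$.
\end{notn}

The next lemma has a familiar analogue for tame representations of the infinite symmetric group \cite{olshanski}.

\begin{lem}\label{lem:overlap}
If $U\cup U'\neq\Omega$, then $p_Up_{U'}=p_{U\cap U'}$.
\end{lem}

\begin{proof}
We may assume that $X=U'\setminus U$ is nonempty. It is a proper subset of $U^c$, so we can identify $U^c$ with $\Omega$ in such a way that $X$ is the box of points whose first coordinate begins with $01$. Let $Y_-$ and $Y_+$ be the boxes defined in the same way by $00$ and $11$. Let $t\in G_{U^c}$ act on the first coordinate by the prefix replacements
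$$00\mapsto0,\qquad01\mapsto10,\qquad1\mapsto11.$$
Then $t^{\pm m}X\subseteq Y_\pm$ for $m\geq2$.

Let $v\in E_{U'}$, and let $u$ be its projection onto the $t$-invariant vectors. For $m\geq 2$, the vector $t^{\pm m}v$ lies in $E_{(U\cap U')\cup Y_\pm}$. Taking Ces\`aro means, we see that $u$ lies in both of these spaces. The complements of the two sets $(U\cap U')\cup Y_\pm$ overlap, and their union is $(U\cap U')^c$. So $u\in E_{U\cap U'}$ by Lemma \ref{lem:frag}. Since $t\in G_{U^c}$, we have $p_Uv=p_Uu=u$, and likewise $p_{U\cap U'}v=u$.
\end{proof}

\begin{lem}\label{lem:contract}
Let $E\in\E$ and $\eta=1-\delta(1/2)/2$. If $U_0\cup U_1\neq\Omega$ and $p_{U_0\cap U_1}v=0$, then
$$\tfrac12\big(\|p_{U_0}v\|+\|p_{U_1}v\|\big)\leq\eta\|v\|.$$
\end{lem}

\begin{proof}
Let $\|v\|=1$. By Lemma \ref{lem:overlap},
$$1=\|v-p_{U_0}p_{U_1}v\|\leq\|v-p_{U_0}v\|+\|v-p_{U_1}v\|.$$
So $\|v-p_{U_a}v\|\geq1/2$ for some $a$. For this $a$, we have $\|p_{U_a}v\|=\|p_{U_a}\frac12(v+p_{U_a}v)\|\leq1-\delta(1/2)$.
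\end{proof}

Fix the chart $e=0_1$, and let $A=e\Omega$. Let $\iota:G\to G_A\subset G$ be the isomorphism onto $G_A$ given by $\iota(g)e=eg$. For an affine isometric action $\rho$ of $G$, put $\disp_\rho(\xi)=\max_{s\in\Sigma}\|\rho(s)\xi-\xi\|$.

\begin{prop}\label{prop:almost}
If $\rho$ is an affine isometric action of $G$ on a uniformly convex space $E$, then $\inf_\xi\disp_{\rho\iota}(\xi)=0$.
\end{prop}

\begin{proof}
Since $G$ is perfect, it acts trivially on the affine quotient $E/\ker p_\emptyset$. We may therefore assume that $p_\emptyset=0$. Let $\mathcal X$ be the affine space $E/\ker p_A$, with the complete metric $\|p_A(\xi-\xi')\|$. The group $G_{A^c}$ acts on $\mathcal X$ by translations, hence trivially.

For $\alpha\in M$, choose $\hat\alpha\in G$ with $\hat\alpha e=e\alpha$. For $v\in E$,
$$\|p_A\hat\alpha^{-1}v\|=\|p_{e\alpha\Omega}\,v\|=\|p_{e\alpha\Omega}\,p_Av\|.$$
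Hence $\rho(\hat\alpha)^{-1}$ induces an affine map $\xi\mapsto\xi\cdot\alpha$ of $\mathcal X$. This map does not depend on $\hat\alpha$, which is unique up to right multiplication by $G_{A^c}$. We obtain a right action of $M$.

For a frame $y$ of $\Omega$, let $\xi\cdot y$ be the barycenter of the points $\xi\cdot\alpha$, for $\alpha\in y$. This defines a right action of the monoid of frames under the matrix product. By Lemma \ref{lem:contract}, a frame with two elements acts as a strict contraction.

Let $o(x,i)$ be the fixed point of $\kappa_i^x$. Commuting contractions have the same fixed point, so $o(x,i)$ is independent of $i$ by Lemma \ref{lem:frames}(2). Since $n\geq2$, part (3) of that lemma shows that it is unchanged when $x$ is split in any direction. By part (1), it is a point $o$ independent of $x$. The formula $\kappa_i^{gx}=g\kappa_i^xg^{-1}$ now gives $o\cdot g=o$ for all $g\in G$. In other words, $G_A$ fixes $o$.

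We finish with the usual argument for commuting subgroups \cite{shalom,brs}. Lift $o$ to $\xi\in E$, and put $b(g)=\rho(g)\xi-\xi$. Then $p_Ab(g)=0$ for $g\in G_A$. If $h\in G_{A^c}$, then $g\in G_A$ displaces $\rho(h)\xi$ by the vector $hb(g)$. It therefore displaces a convex combination $\sum c_h\rho(h)\xi$ by $\sum c_h\,hb(g)$. By the mean ergodic theorem, these vectors can be made arbitrarily small for all $g\in\iota(\Sigma)$ at once.
\end{proof}

\begin{prop}\label{prop:bounded}
There is a constant $c\geq1$ such that $\|\rho(g)\xi-\xi\|\leq c\,\disp_\rho(\xi)$ for all $g\in G$, all affine actions $\rho$ with linear part in $\E$, and all points $\xi$.
\end{prop}

\begin{proof}
We first claim that there is an $r$ with the following property: for all $\rho$ and $\xi$, some point $\xi'$ satisfies
$$\|\xi'-\xi\|\leq r\disp_\rho(\xi)\quad\text{and}\quad\disp_{\rho\iota}(\xi')\leq\tfrac12\disp_\rho(\xi).$$
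Otherwise, choose a counterexample for each integer $r$, normalized so that $\xi=0$ and $\disp_\rho(0)=1$. The ultraproduct of these actions contradicts Proposition \ref{prop:almost}.

Now suppose that $\disp_\rho(\xi)\leq1$, and let $\rho_m=\rho\iota^m$. Repeated use of the claim gives points $\xi=\xi_0,\xi_1,\dots$ with
$$\disp_{\rho_m}(\xi_m)\leq2^{-m}\quad\text{and}\quad\|\xi_{m+1}-\xi_m\|\leq r2^{-m}.$$
Choose $t\in G$ with $te=e^2$, and let $\ell$ be its word length. Then $\iota^2(g)=t\iota(g)t^{-1}$ for all $g$. Fix $g$, and put $d_m=\|\rho_m(\iota g)\xi_m-\xi_m\|$. Since
$$\rho_m(\iota g)=\rho_m(t)^{-1}\rho_{m+1}(\iota g)\rho_m(t)\quad\text{and}\quad\|\rho_m(t)\xi_m-\xi_{m+1}\|\leq(\ell+r)2^{-m},$$
we have $d_m\leq d_{m+1}+2(\ell+r)2^{-m}$. Moreover $d_m\to0$, because $g$ is fixed. Hence $d_0\leq4(\ell+r)$.

This proves the estimate for elements of $G_A$, and so, with another constant, for any fixed conjugate of $G_A$. By Lemma \ref{lem:frag}, $G$ is a product of five such conjugates.
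\end{proof}

\begin{defn}
Let $\B$ be the Banach algebra obtained by separating and completing $\R G$ for the seminorm $\sup_{E\in\E}\|\cdot\|_{E\to E}$.
\end{defn}

Every $E\in\E$ is a $\B$-module, and an element of $\B$ that acts as zero on all of them is zero. Every endomorphism of $G$ extends to a contractive endomorphism of $\B$. The construction of Kazhdan projections from a uniform spectral gap is standard \cite{dn}, and we recall it in the form we need.

\begin{cor}\label{cor:kazhdan}
The projections $p_U$ are given by idempotents of $\B$, and $\B\otimes_{G_{U^c}}\R\cong\B p_U$.
\end{cor}

\begin{proof}
Let $\tau=|\Sigma|^{-1}\sum_{s\in\Sigma}\frac12(1+s)$, and let $v\in\ker p_\emptyset$ be a unit vector. Since $0$ lies in the closed convex hull of $Gv$, we have $\sup_g\|gv-v\|\geq1$. By Proposition \ref{prop:bounded}, some $s\in\Sigma$ moves $v$ by at least $1/c$. Hence $\|\tau v\|\leq1-\delta(1/c)/|\Sigma|$.

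It follows that $\tau^m$ converges exponentially fast in $\B$ to an idempotent that acts as $p_\emptyset$. The identity
$$1-p_\emptyset=\sum_{m\geq0}(\tau^m-p_\emptyset)\,(1-\tau)$$
shows that the left ideal generated by the elements $1-g$ is $\B(1-p_\emptyset)$. This settles the case $U=\emptyset$. For other $U\neq\Omega$, apply the endomorphism of $\B$ induced by an isomorphism $G\cong G_{U^c}$. The case $U=\Omega$ is trivial.
\end{proof}

\subsection{The interchange operators}\label{sec:operators}

Fix $j\geq0$ and charts $e_1,\dots,e_j$ of $\Omega$ with disjoint images, whose union $U$ is not $\Omega$. If $\alpha:U\to U$ is an admissible injection, extend it to $\hat\alpha\in G$ and put
$$S_\alpha=\hat\alpha p_U=p_{\alpha U}\hat\alpha,\qquad S_\alpha^*=p_U\hat\alpha^{-1}=\hat\alpha^{-1}p_{\alpha U}.$$
These elements do not depend on the extension. They lie in the algebra $p_U\B p_U$, whose unit we write as $1$, and so they act on $E_U$. They satisfy
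$$S_\alpha S_\beta=S_{\alpha\beta},\qquad S_\beta^*S_\alpha^*=S_{\alpha\beta}^*,\qquad S_\alpha^*S_\alpha=1.$$
The star is only notation, although it does denote the adjoint on a Hilbert space.

\begin{defn}\label{defn:D}
For $1\leq l\leq j$, let $a_i^l:U\to U$ be determined by $a_i^le_l=e_la_i$ and $a_i^le_m=e_m$ for $m\neq l$. Put
$$D_i^l=S_{0_i^l}+S_{1_i^l}-1.$$
The group $\mathfrak S_j$ acts on $U$ by permuting the charts $e_l$, and hence it acts on $E_U$. Define
$$\mathcal H_j(E)=\Big(E_U\Big/\sum_{l,i}D_i^lE_U\Big)\otimes_{\mathfrak S_j}\sgn^{\otimes n}.$$
In particular, $\mathcal H_0(E)=E^G$.
\end{defn}

\begin{prop}\label{prop:inverse}
Each $D_i^l$ has a left inverse $\bar D_i^l\in p_U\B p_U$. These inverses can be chosen so that $D_i^l$ and $\bar D_i^l$ commute with $D_{i'}^{l'}$ and $\bar D_{i'}^{l'}$ whenever $(l,i)\neq(l',i')$.
\end{prop}

\begin{proof}
Let $\alpha=a_i^l$ and $\beta=(a')_{i'}^{l'}$, with $(l,i)\neq(l',i')$. By (\ref{eqn:interchange}), we have $\alpha\beta=\beta\alpha$ and $\alpha U\cap\beta U=\alpha\beta U$. The elements $\hat\alpha\hat\beta$ and $\hat\beta\hat\alpha$ agree on $U$, so $p_{\alpha\beta U}=\hat\alpha\hat\beta p_U(\hat\beta\hat\alpha)^{-1}$. Lemma \ref{lem:overlap} then gives
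$$S_\alpha^*S_\beta=\hat\alpha^{-1}p_{\alpha U}p_{\beta U}\hat\beta=\hat\alpha^{-1}p_{\alpha\beta U}\hat\beta=\hat\beta p_U\hat\alpha^{-1}=S_\beta S_\alpha^*.$$
Thus the closed subalgebras generated by the elements $S_{a_i^l}$ and $S_{a_i^l}^*$, for different pairs $(l,i)$, commute with each other. It suffices to find a left inverse of $D_i^l$ in the corresponding subalgebra.

Abbreviate $S_a=S_{a_i^l}$, and let $q=p_{U\setminus e_l\Omega}$. The extensions of $0_i^l$ and $1_i^l$ fix $U\setminus e_l\Omega$ pointwise. By Lemma \ref{lem:overlap},
$$S_0^*S_1=S_1^*S_0=q\quad\text{and}\quad S_a^*q=qS_a^*=q.$$
Put $\theta=\frac12(S_0^*+S_1^*)$. Then
$$\theta D_i^l=1-(\theta-q).$$
By Lemma \ref{lem:contract}, $\theta$ has norm at most $\eta<1$ on $E_U\cap\ker q$, for every $E\in\E$. So $(\theta-q)^m=\theta^m(1-q)$ has norm at most $2\eta^m$, and we can take $\bar D_i^l=\sum_{m\geq0}(\theta-q)^m\,\theta$.
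\end{proof}

\subsection{Cohomology in arbitrary degree}

We can now state the main result.

\begin{thm}\label{thm:main}
Let $n\geq2$, and let $E$ be a uniformly bounded representation of $nV$ on a superreflexive Banach space. Then $H^k(nV,E)=0$ if $n$ does not divide $k$, and
$$H^{jn}(nV,E)\cong\mathcal H_j(E)$$
for all $j\geq0$.
\end{thm}

We first organize a resolution of $G$ as a commutative algebra. We then state three propositions about this algebra and deduce the theorem from them.

Let $\cat B$ be the linear category whose objects are the spaces, in which $\cat B(U,U')$ is the completion of $\R\,\cat G(U,U')$. For nonempty spaces we use the seminorm defining $\B$, transported along any isomorphisms $U\cong\Omega\cong U'$. Endomorphisms of $G$ extend contractively to $\B$, so disjoint union extends to a symmetric monoidal structure on $\cat B$.

Let $\cat{Mod}$ be the category of linear functors from $\cat B$ to vector spaces, with Day convolution $\otimes$ and unit $\one$. No topology is imposed on these vector spaces. An object $N$ amounts to a vector space $N(\emptyset)$ and a $\B$-module $N(\Omega)$. Tensor products of projective objects are projective.

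Functors on $\cat G$ have their own Day convolution, given by
$$(N\otimes N')(U)=\bigoplus_{U=U_1\sqcup U_2}N(U_1)\otimes N'(U_2).$$
Extension of scalars from $\cat G$ to $\cat B$ is symmetric monoidal and preserves colimits. On $\Omega$ it is given by $\B\otimes_G-$.

\begin{notn}
Let $R$, $P$ and $\F_q$ be the extensions of scalars of the functors that send a space $U$, respectively, to
$$\R,\qquad\R\,\cat G(\Omega,U),\qquad\R\{x_0\leq\dots\leq x_q\text{ frames of }U\}.$$
\end{notn}

The object $R$ is a commutative algebra, and it is projective by Corollary \ref{cor:kazhdan}. Union of frames makes $\F$ a simplicial commutative algebra, with an augmentation $\epsilon:\F\to R$. By Lemma \ref{lem:frames}(1), the poset of frames of a space is contractible, so $\pi_0\F=R$. The group $G$ acts on the frames of $\Omega$ with finite stabilizers. The chain complex of this poset is therefore a projective resolution of $\R$ over $\R G$, and
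\begin{equation}\label{eqn:cohomology}
H^*(G,E)=H^*\big(\Hom_\B(\F(\Omega),E)\big)\qquad(E\in\E).
\end{equation}

A chain $x_0\leq\dots\leq x_q$ decomposes uniquely into chains indexed by the charts of $x_0$. Hence $\F_q=\Sym(\mathcal K_q)$, where $\mathcal K_q$ is spanned by the chains in which $x_0$ has one element. The object $\mathcal K_q$ is a direct sum of copies of $P$.

\begin{notn}
Let $\F'=R\otimes\F$, let $\I$ be the kernel of the augmentation $\F'\to R\otimes R\to R$, and let $L=\I/\I^2$.
\end{notn}

The substitution $k\mapsto1\otimes k-\epsilon(k)\otimes1$ identifies $L_q$ with $R\otimes\mathcal K_q$. It identifies $\F'_q$ with $\Sym_R(L_q)$ and $\I_q^j$ with $\Sym_R^{\geq j}(L_q)$. In particular, there is an isomorphism of simplicial objects
$$\I^j/\I^{j+1}\cong\Sym_R^j(L).$$

The free $R$-module $R\otimes P$ is the extension of scalars of the functor spanned by all charts of $U$. The monoid $M$ acts on it by precomposition.

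\begin{prop}\label{prop:koszul}
As a complex of $R$-modules, the normalized chain complex of $L$ is homotopy equivalent to the Koszul complex $K$ of the commuting endomorphisms $0_i+1_i-1$ of $R\otimes P$, where $1\leq i\leq n$.
\end{prop}

\begin{prop}\label{prop:layers}
The homotopy of $\Sym_R^j(L)$ is concentrated in degree $jn$, where it is a projective object $Q_j$ of $\cat{Mod}$. For $E\in\E$, we have $\Hom_\B(Q_j(\Omega),E)\cong\mathcal H_j(E)$.
\end{prop}

\begin{prop}\label{prop:compare}
For $J\geq1$, the composite $\F\to\F'\to\F'/\I^J$ induces an isomorphism on $\pi_k$ for all $k<Jn$.
\end{prop}

The first and third of these are proved in the appendix. We prove the second here, and then the theorem.

\begin{proof}[Proof of Proposition \ref{prop:layers}]
The case $j=0$ is clear, so let $j\geq1$. By Proposition \ref{prop:koszul} and the Eilenberg--Zilber theorem, the shuffle map gives an $\mathfrak S_j$-equivariant quasi-isomorphism from $K^{\otimes_Rj}$ to the normalized chains of $L^{\otimes_Rj}$. Passage to $\mathfrak S_j$-coinvariants is exact, so it suffices to study $K^{\otimes_Rj}$.

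This complex vanishes on $\emptyset$. Let $M_j$ be the set of $j$-tuples of charts of $\Omega$ with disjoint images. The value of $K^{\otimes_Rj}$ on $\Omega$ is the Koszul complex of $\B\otimes_G\R M_j$ for the $jn$ endomorphisms that apply $0_i+1_i-1$ to the $l^{\text{th}}$ chart.

The tuples that do not cover $\Omega$ span a subcomplex. On the quotient each endomorphism is $-1$, so the quotient is contractible. The tuples that do not cover $\Omega$ form the $G$-orbit of $(e_1,\dots,e_j)$, whose stabilizer is $G_{U^c}$. By Corollary \ref{cor:kazhdan}, the subcomplex is the Koszul complex of $\B p_U$ for right multiplication by the elements $D_i^l$.

By Proposition \ref{prop:inverse}, each of these endomorphisms is split surjective, and both it and its splitting commute with the other endomorphisms and their splittings. Eliminating them one at a time shows that the Koszul complex is homotopy equivalent to the projective module
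$$\B\prod_{l,i}\big(p_U-D_i^l\bar D_i^l\big),$$
placed in degree $jn$. The space of $\B$-linear maps from this module to $E$ is the top cohomology of the dual Koszul complex, namely $E_U/\sum D_i^lE_U$. Finally, $\mathfrak S_j$ permutes $j$ blocks of $n$ odd generators in the top exterior power, which accounts for the twist by $\sgn^{\otimes n}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Renorm $E$, and choose $\delta$ so that $E\in\E$. The quotient $\F'/\I^J$ has a finite filtration with layers $\Sym_R^j(L)$, for $j<J$. By Proposition \ref{prop:layers}, the homotopy of these layers lies in the degrees $jn$. No two of these degrees are adjacent, since $n\geq2$, so all connecting maps vanish. Taking $J$ large in Proposition \ref{prop:compare}, we find that
\begin{equation}\label{eqn:homotopy}
\pi_{jn}\F\cong Q_j,\qquad\pi_k\F=0\ \text{ if }n\nmid k.
\end{equation}
The chain complex of $\F(\Omega)$ is thus a bounded below complex of projective $\B$-modules with projective homology. Such a complex is homotopy equivalent to its homology. The theorem now follows from (\ref{eqn:cohomology}) and Proposition \ref{prop:layers}.
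\end{proof}

\section{Higher property (T)}

\subsection{Nonvanishing}

We show next that the vanishing statement in Theorem \ref{thm:main} cannot be extended to any other degree.

\begin{prop}\label{prop:nonzero}
For $j\geq1$ and $U$ as in Section \ref{sec:operators}, the representation $E=\ell^2(G/G_{U^c})$ has no nonzero invariant vector, and $H^{jn}(G,E)\neq0$.
\end{prop}

\begin{proof}
Identify $G/G_{U^c}$ with the set of tuples in $M_j$ that do not cover $\Omega$. This is a single infinite orbit, so $E^G=0$. A tuple whose images lie in $U$ is fixed by $G_{U^c}$, and every other tuple has an infinite $G_{U^c}$-orbit. Thus $E_U$ is the $\ell^2$-space of the tuples with images in $U$, and $S_\alpha$ acts on it by composition with $\alpha$.

Writing $[\alpha_1,\dots,\alpha_j]$ for the basis vectors, put
$$v=\sum_{w_1,\dots,w_j\in W}2^{-|w_1|-\dots-|w_j|}\,[e_1w_1,\dots,e_jw_j].$$
Then $\|v\|^2=\big(\sum_{m\geq0}2^m4^{-m}\big)^{jn}$ is finite. We have $S_{a_i^l}^*v=\frac12v$ for all $a$, $i$ and $l$. So $v$ is orthogonal to every subspace $D_i^lE_U$, and the same holds for its translates $\sigma v$, where $\sigma\in\mathfrak S_j$.

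These translates have disjoint supports. Hence $\sum_\sigma\sgn(\sigma)^n\sigma v$ is nonzero, and pairing with it defines a nonzero functional on $\mathcal H_j(E)$.
\end{proof}

\begin{cor}
For $n\geq2$ and $k\geq1$, the following are equivalent.
\begin{enumerate}
\item $H^k(nV,E)=0$ for every unitary representation $E$ without invariant vectors.
\item $H^k(nV,E)=0$ for every uniformly bounded representation $E$ on a superreflexive Banach space.
\item $n$ does not divide $k$.
\end{enumerate}
In particular, $nV$ has property $[T_{n-1}]$ and does not have property $(T_n)$.
\end{cor}

\begin{rmk}
If $E=\R$, then every $D_i^l$ is the identity. If $E=\ell^2(G)$, then $E_U=0$. In both cases Theorem \ref{thm:main} gives vanishing in all positive degrees, in agreement with \cite{li} and \cite{thumann}.
\end{rmk}

\subsection{Closed range in all degrees}

The proof also shows that the nonzero cohomology groups are Banach spaces.

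\begin{cor}
For $n\geq2$ and $E$ as in Theorem \ref{thm:main}, the space $H^k(nV,E)$ is Hausdorff for every $k$.
\end{cor}

\begin{proof}
Since $G$ is of type $F_\infty$ \cite{fmwz}, there is a resolution $F_*$ of $\R$ by finitely generated free $\R G$-modules. The complex $\B\otimes_GF_*$ is homotopy equivalent to the chain complex of $\F(\Omega)$, so it has projective homology by (\ref{eqn:homotopy}). It therefore admits $\B$-linear maps $h$ of degree $1$ with $\partial h\partial=\partial$. These are finite matrices over $\B$, so they induce bounded operators on $\Hom_G(F_*,E)$. Each space of coboundaries is then the range of a bounded idempotent, and hence is closed.
\end{proof}

\appendix

\section{Proofs of Propositions \ref{prop:koszul} and \ref{prop:compare}}

\subsection{Intervals of dyadic frames}

The following analysis of intervals goes back to Stein \cite{stein}, and was carried out for $nV$ in \cite{fmwz}. For a dyadic frame $y$, let $I(y)$ be the set of $i$ such that every chart in $y$ has a nonempty $i^{\text{th}}$ word.

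\begin{lem}\label{lem:interval}
Let $y>1$ be a dyadic frame. The open interval $(1,y)$ deformation retracts onto its subposet
$$\{\kappa_I\mid\emptyset\neq I\subseteq I(y),\ \kappa_I\neq y\}.$$
In particular, it is contractible unless $y=\kappa_{I(y)}$.
\end{lem}

\begin{proof}
We claim that $\kappa_I\leq z$ if and only if $I\subseteq I(z)$, for any dyadic frame $z$. Necessity is clear.

For sufficiency, suppose first that $I=\{i\}$, and induct on the cardinality of $z$. Since $z\neq1$, we have $z\geq\kappa_{i'}$ for some $i'$. If $i'\neq i$, then $i\in I(z_\beta)$ for both $\beta\in\kappa_{i'}$. By induction $z_\beta\geq\kappa_i$, and so
$$z\geq\kappa_{i'}\kappa_i=\kappa_i\kappa_{i'}\geq\kappa_i.$$
For general $I$, choose $i\in I$ and apply induction on $|I|$ to the frames $z_\beta$, for $\beta\in\kappa_i$. This proves the claim.

The map $z\mapsto\kappa_{I(z)}$ is therefore order preserving, and $1<\kappa_{I(z)}\leq z$ when $z>1$. It is the required retraction. If $y\neq\kappa_{I(y)}$, then its image has a greatest element.
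\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:koszul}]
Let $L_q^0$ be the free left $\R M$-module on the symbols $[y_1|\cdots|y_q]$, where $y_1\leq\dots\leq y_q$ are dyadic frames. Then $L_q=(R\otimes P)\otimes_{\R M}L_q^0$. For $r\geq1$, the face map $d_r$ omits $y_r$. In $\F$, the face map $d_0$ sends a generator to a product of generators indexed by the charts in $y_1$. By the Leibniz rule, it acts on $\I/\I^2$ by
$$d_0[y_1|\cdots|y_q]=\sum_{\beta\in y_1}\beta\,[(y_2)_\beta|\cdots|(y_q)_\beta].$$
The normalized complex of $L^0$ is free on the symbols with $1<y_1<\dots<y_q$.

For $I=\{i_1<\dots<i_q\}$, put
$$\varepsilon_I=\sum_{\sigma\in\mathfrak S_q}\sgn(\sigma)\,\big[\kappa_{i_{\sigma(1)}}\,\big|\,\kappa_{i_{\sigma(1)}}\kappa_{i_{\sigma(2)}}\,\big|\cdots\big|\,\kappa_I\big].$$
The inner faces cancel in pairs, because the $\kappa_i$ commute. The first and last faces give
$$\partial\varepsilon_I=\sum_{r=1}^q(-1)^{r-1}\,(0_{i_r}+1_{i_r}-1)\,\varepsilon_{I\setminus\{i_r\}}.$$
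So the elements $\varepsilon_I$ span a Koszul subcomplex $K^0$.

Filter both complexes by the cardinality of the last frame $y_q$, with the convention $y_0=1$. The first and last faces lower the filtration. The associated graded of the normalized complex is thus the sum of $\R M$, in degree $0$, and of the complexes
$$\R M\otimes\widetilde C_{*-2}\big((1,y)\big),\qquad y>1.$$
By Lemma \ref{lem:interval}, the summand for $y$ is acyclic unless $y=\kappa_I$ for some $I$. In that case the interval retracts onto the boundary of a simplex with vertex set $I$, and $\varepsilon_I$ represents its fundamental class.

The inclusion of $K^0$ is therefore a quasi-isomorphism of bounded below complexes of free $\R M$-modules, and hence a homotopy equivalence. Apply $(R\otimes P)\otimes_{\R M}-$.
\end{proof}

\subsection{Convergence of the filtration}

We work in the derived $\infty$-category of $\cat{Mod}$, with the derived Day convolution $\lot$; see \cite{lurie} for algebras and modules in this setting. Tensor products of connective objects are connective, and $\pi_0$ is monoidal on them. The simplicial objects $R$, $\F$, $\F'$, $\I^w$ and $\F'/\I^J$ are degreewise projective. They therefore define connective commutative algebras and modules, whose absolute tensor products need not be derived.

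We use the following form of Nakayama's lemma. If $N$ is a connective commutative algebra and $Z$ is a connective $N$-module, then
\begin{equation}\label{eqn:nakayama}
\text{$Z$ and $Z\lot_N\pi_0N$ have the same lowest nonzero homotopy object.}
\end{equation}
Indeed, if that object is $\pi_kZ$, then the tensor product has no homotopy below degree $k$, and its $\pi_k$ is $\pi_kZ\otimes_{\pi_0N}\pi_0N$.

The main difficulty is that $\pi_0\F'=R\otimes R$ differs from $R$, so the powers of $\I$ do not become highly connected. The Kazhdan projections remove this difficulty, by making $R$ behave like a separable algebra.

\begin{lem}\label{lem:separable}
Multiplication induces an equivalence $R\lot_{R\otimes R}R\simeq R$.
\end{lem}

\begin{proof}
Write $R=\one\oplus\bar R$, where the ideal $\bar R$ is supported on the nonempty spaces. Let $\mu:\bar R\otimes\bar R\to\bar R$ be its multiplication. For a nonempty space $U$, let $t_U$ be the generator of $\bar R(U)$, and let $k_U\in\cat B(U,U)$ be the projection onto the invariants of $\cat G(U,U)$. If $U\subseteq\Omega$, then $k_U$ acts on values at $\Omega$ as $p_{U^c}$. Define $\Delta:\bar R\to\bar R\otimes\bar R$ by
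$$\Delta(t_U)=k_U(t_{U_1}\otimes t_{U_2}),$$
where $U=U_1\sqcup U_2$ is any decomposition into nonempty clopen sets. The choice is immaterial, since $\cat G(U,U)$ acts transitively on such decompositions. Clearly $\mu\Delta$ is the identity.

Let $\Omega=U_1\sqcup U_2\sqcup U_3$ with nonempty parts, and write $U_{12}=U_1\cup U_2$ and $U_{23}=U_2\cup U_3$. The element $t_{U_1}\otimes t_{U_{23}}$ generates $(\bar R\otimes\bar R)(\Omega)$. By Lemma \ref{lem:overlap}, $k_{U_{23}}k_{U_{12}}=k_\Omega$. Hence
\begin{align*}
(\mu\otimes1)(1\otimes\Delta)(t_{U_1}\otimes t_{U_{23}})&=k_{U_{23}}(t_{U_{12}}\otimes t_{U_3})=k_{U_{23}}k_{U_{12}}(t_{U_{12}}\otimes t_{U_3})\\
&=k_\Omega(t_{U_{12}}\otimes t_{U_3})=\Delta\mu(t_{U_1}\otimes t_{U_{23}}).
\end{align*}
Thus $\Delta$ is a map of left $R$-modules, and by symmetry a map of bimodules.

It follows that $\bar R$ is a summand of the free $R$-module $R\otimes\bar R$. It also follows that, as a bimodule, $\bar R$ is a summand of $\bar R\otimes\bar R$, and therefore of a free bimodule on a projective object. So $\bar R\lot_R\one$ and $\bar R\lot_{R\otimes R}R$ have homotopy only in degree $0$. The first of these is $\bar R/\bar R^2=0$. Since $\one=R/\bar R$, we obtain
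$$\one\lot_{R\otimes R}R\simeq\one\lot_R\one\simeq\one.$$
By the exact sequence $0\to\bar R\to R\to\one\to0$, the object $R\lot_{R\otimes R}R$ has homotopy only in degree $0$, where it is $R$.
\end{proof}

The next lemma adapts the argument of Quillen's convergence theorem \cite{quillen}.

\begin{lem}\label{lem:quillen}
We have $\pi_k(R\lot_{\F'}\I^J)=0$ for $k<Jn$.
\end{lem}

\begin{proof}
Let $Z_w=R\lot_{\F'}\I^w$, and fix $k<Jn$. By Proposition \ref{prop:layers}, the cofiber $R\lot_{\F'}(\I^w/\I^{w+1})$ of $Z_{w+1}\to Z_w$ has no homotopy below degree $wn$. So $\pi_kZ_{w+1}\to\pi_kZ_w$ is surjective for every $w\geq J$.

On the other hand, there is a first quadrant spectral sequence
$$E^1_{q,s}=\Tor_s^{\F'_q}(R,\I_q^w)\Longrightarrow\pi_{q+s}Z_w.$$
For fixed $q$, these $\Tor$ objects are the homology of the Koszul complex with terms $\Lambda_R^s(L_q)\otimes_R\Sym_R^{\geq w}(L_q)$. Grade this complex by total weight in $L_q$. The untruncated Koszul complex is contractible in each positive weight, by the Euler homotopy. Hence $\Tor_s^{\F'_q}(R,\I_q^w)$ is concentrated in weight $s+w$.

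The inclusion $\I_q^{w+1}\to\I_q^w$ preserves weight, so it induces the zero map on $E^1$. The filtration of $\pi_kZ_w$ has at most $k+1$ nonzero layers. Therefore the map $\pi_kZ_{J+k+1}\to\pi_kZ_J$ is zero. It is also surjective, so $\pi_kZ_J=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:compare}]
Let $T=\F'/\I^J$. By Proposition \ref{prop:layers}, $\pi_0T=R$. Consider the connective commutative algebra
$$N=R\lot_\F T\simeq(R\otimes R)\lot_{\F'}T.$$
We have $\pi_0N=R$, and the map $R\otimes R\to\pi_0N$ is the multiplication of $R$.

The cofiber of the map
$$N\longrightarrow R\lot_{R\otimes R}N\simeq R\lot_{\F'}T$$
is a connective $N$-module. Its tensor product over $N$ with $\pi_0N$ is the cofiber of $R\to R\lot_{R\otimes R}R$, which vanishes by Lemma \ref{lem:separable}. By (\ref{eqn:nakayama}), we conclude that $N\simeq R\lot_{\F'}T$.

The cofiber sequence
$$R\lot_{\F'}\I^J\longrightarrow R\longrightarrow R\lot_{\F'}T$$
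and Lemma \ref{lem:quillen} now show that $\pi_kN=0$ for $0<k\leq Jn$.

Finally, let $Z$ be the cofiber of $\F\to T$, regarded as an $\F$-module. Then $R\lot_\F Z$ is the cofiber of $R\to N$, so it has no homotopy in degrees at most $Jn$. Since $\pi_0\F=R$, the same holds for $Z$, by (\ref{eqn:nakayama}). Hence $\pi_k\F\to\pi_kT$ is an isomorphism for $k<Jn$.
\end{proof}

\end{document}
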